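\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Exponential Instability of Ergoregions]
{Exponential Instability of Ergoregions without Horizon: The Axisymmetric Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Friedman predicted in 1978 that a stationary spacetime with an ergoregion and no horizon is unstable. The proof for scalar waves, due to Moschidis, yields unbounded solutions but no rate of growth. We show that on asymptotically flat axisymmetric spacetimes the instability is always exponential, for massless and for massive fields. Growing modes exist for every large azimuthal number $m$. Their number obeys a Weyl law, and their growth rates are exponentially small in $m$. For massless fields the number equals the Morse index of the energy, under a condition at frequency zero which holds for every $m$ if the frame dragging is azimuthal and has one sign.
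\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma\subset\R^d$, $d\geq2$, be a connected open set with smooth boundary whose complement is compact, possibly empty. Suppose that $\Sigma$ is invariant under the rotations generated by $\Phi=x_1\partial_2-x_2\partial_1=\partial_\varphi$. On $\R\times\bar\Sigma$ we consider a Lorentzian metric
$$g=-N^2dt^2+h_{jk}(dx^j+\beta^jdt)(dx^k+\beta^kdt).$$
The lapse $N>0$, the shift $\beta$ and the Riemannian metric $h$ are smooth on $\bar\Sigma$, independent of $t$, and invariant under these rotations. Thus $T=\partial_t$ and $\Phi$ are Killing fields. Two hypotheses are in force throughout.

\medskip

\noindent
{\bf (H1)} $\partial^\alpha(N-1,\beta,h-I)=O(|x|^{-1-|\alpha|})$ as $|x|\to\infty$, for all $\alpha$.\\
{\bf (H2)} At each point of $\bar\Sigma$, some vector $T+z\Phi$, $z\in\R$, is timelike.

\medskip

\noindent
The first is asymptotic flatness. The second is the form in which the absence of a horizon enters. It is automatic if $\beta=-\varpi\Phi$ with a function $\varpi$, which is the usual form of the metric of a rotating star. The {\em ergoregion} is the set
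$$\cE=\{x\in\Sigma:\ g(T,T)>0\}.$$

Given a mass $\mu\geq0$, we study
\begin{equation}\label{KG}
\Box_g\phi=\mu^2\phi\quad\mbox{in }\R\times\Sigma,
\end{equation}
with the Dirichlet or the Neumann condition on $\R\times\partial\Sigma$. Accordingly, let $X=H^1_0(\Sigma)$ or $X=H^1(\Sigma)$. Integrals over $\Sigma$, the inner product $(u|w)$ and the norm $\|u\|$ refer to the measure $\rho\,dx$, where $\rho=N^{-1}\sqrt{\det h}$. Vector fields act as derivations, and $\langle\xi,\eta\rangle_*=N^2h^{jk}\xi_j\bar\eta_k$. With
\begin{align*}
G(u,w)&=(u|\beta w)-(\beta u|w),\\
V(u,w)&=\int\langle\nabla u,\nabla w\rangle_*-(\beta u|\beta w)+\mu^2(N^2u|w),
\end{align*}
the weak form of the problem is
\begin{equation}\label{weak}
(\phi_{tt}|w)+G(\phi_t,w)+V(\phi,w)=0,\quad w\in X.
\end{equation}
We write $V(u)=V(u,u)$, and similarly for other forms. Since $G$ is skew-Hermitian, the energy
$${\sf E}=\|\phi_t\|^2+V(\phi)$$
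is conserved. It is indefinite precisely when $\cE\neq\emptyset$.

For an integer $m$ let $X_m=\{u\in X:\Phi u=imu\}$. We denote by $\kappa_m$ the {\em Morse index} of $V$ on $X_m$, that is, the maximal dimension of a subspace on which $V$ is negative definite. A {\em growing mode} is a solution $e^{\lambda t}u$ with $0\neq u\in X_m$ and $\re\lambda>0$. We count such modes with algebraic multiplicity: $n_m$ is the dimension of the space of solutions which are finite sums of terms $t^ke^{\lambda t}u$, with $u\in X_m$ and $\re\lambda>0$.

\begin{theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}, and let $\mu\geq0$ and $m\neq0$.\\
{\bf (i)} $n_m\leq\kappa_m<\infty$.\\
{\bf (ii)} If $\mu=0$ and $G$ is non-degenerate on the space of stationary solutions in $X_m$, then $n_m=\kappa_m$. The condition on $G$ holds for every $m$ if $\beta=-\varpi\Phi$ with $\varpi\geq0$.\\
{\bf (iii)} In all cases,
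$$n_m=c_g|m|^{d-1}+o(|m|^{d-1})\quad\mbox{as }|m|\to\infty.$$
The constant $c_g$ is given by \eqref{cg}, and $c_g>0$ if and only if $\cE\neq\emptyset$.\\
{\bf (iv)} There are $C,\tau>0$, independent of $m$, such that $\re\lambda\leq Ce^{-\tau|m|}$ for every growing mode in $X_m$.\\
{\bf (v)} Let $\cE\neq\emptyset$. There are a bounded set $K\subset\Sigma$, a number $\gamma>0$, and a bounded linear functional $L$ on $X\times L_2(\Sigma)$ which does not vanish identically on $C_c^\infty(\Sigma)^2$, with the following property. Every solution $\phi\in C^2(\R_+;X)$ with $L(\phi(0),\phi_t(0))\neq0$ satisfies
$$\liminf_{t\to\infty}\,e^{-2\gamma t}\int_K|\nabla\phi(t)|^2>0.$$
\end{theorem}

If $\cE=\emptyset$ then $V\geq0$, and identity \eqref{id} below excludes growing modes. So {\em growing modes exist if and only if there is an ergoregion}. Assertion (ii) applies, for instance, to a Kerr exterior cut off by a reflecting wall outside the horizon, and to the hydrodynamic vortex. For the vortex the numbers $n_m$ are computed in the Appendix.

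The instability was discovered by Friedman \cite{Fr}. He argued that a wave of negative energy can radiate only positive energy to infinity, and so cannot decay. Comins and Schutz \cite{CS} found growing modes for a model star by the WKB method, with rates exponentially small in $m$. Numerical studies of particular backgrounds include \cite{YE,OCC,MPF}; see \cite{BCP} for a survey.

The closest rigorous result is that of Moschidis \cite{Mo18}. Under a unique continuation hypothesis he proved that there are massless waves with compactly supported data whose local energy has upper limit $+\infty$. His proof is by contradiction and produces neither a mode nor a rate. Growing modes have been constructed by separation of variables for special equations on black hole backgrounds \cite{SR,Mo17}. As far as we know, their existence for a general ergoregion without horizon has remained open, also under axial symmetry. Theorem \ref{main} settles the axisymmetric case. The theorem of \cite{Mo18} needs no axial symmetry and admits horizons disjoint from $\cE$. We do not treat these two situations.

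The method comes from the stability analysis of two-phase flows with phase transitions by Pr\"uss, Shimizu and Wilke \cite[Section 4]{PSW}. There an energy identity controls the eigenvalues in the right half-plane, and the eigenvalue problem is reduced to a self-adjoint family $B_\lambda$. This family is positive for large $\lambda$, and $B_0$ is a multiple of the second variation of the interface area. Unstable eigenvalues are then found by following the eigenvalues of $B_\lambda$ through zero, and the eigenvalue $\lambda=0$ is examined separately.

Equation \eqref{weak} has no dissipation, and the term $G$ destroys self-adjointness. We therefore add friction, deform $G$ to zero, and carry out the count of \cite{PSW}. When the friction is removed, radiation to infinity keeps the eigenvalues off the imaginary axis, except at frequencies of modulus at most $\mu$. The main new estimate, Theorem \ref{low}, shows that only a vanishing fraction of the eigenvalues can be lost there.

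That friction turns a Morse index into a number of unstable modes is the classical Kelvin--Tait--Chetaev principle; see \cite{Sh} for operator versions. Upper bounds such as (i) are known from the theory of Klein--Gordon equations in Pontryagin spaces \cite{LNT}. The proof of (iv) uses exponential weights in the manner of Agmon \cite{Ag}.

In Section 2 we pass to a frame in which the problem is elliptic for fixed $m$. Section 3 gives the asymptotics of the Morse index. In Section 4 we count the unstable eigenvalues and prove (i)--(iii). Assertions (iv) and (v) are proved in Section 5. The low frequency estimate is deferred to Section 6, and the Appendix contains explicit computations.

\section{Transformation to a Co-Rotating Frame}

Complex conjugation exchanges $m$ and $-m$, so from now on $m\geq1$. Constants $C$ may depend on $g$ and $\mu$. Unless stated otherwise, they do not depend on $m$ or on the parameters $\ve,s$ introduced below. We often use the pointwise inequality
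\begin{equation}\label{hardy}
m|u|=|\Phi u|\leq|x|\,|\nabla u|,\quad u\in X_m.
\end{equation}

\subsection{The frame}
We have $g(T+z\Phi,T+z\Phi)=|\beta+z\Phi|_h^2-N^2$. Hence at each point the numbers $z$ in (H2) form an open interval. This interval contains $0$ on the axis $x_1=x_2=0$ and for large $|x|$. An invariant partition of unity therefore gives a real invariant function $\Omega\in C_c^\infty(\bar\Sigma)$, vanishing near the axis, such that $T+\Omega\Phi$ is timelike everywhere. By compactness and (H1), the field $b=\beta+\Omega\Phi$ satisfies
\begin{equation}\label{theta}
|b\cdot\xi|\leq\theta|\xi|_*\quad\mbox{on }\bar\Sigma,\quad\mbox{for some }\theta<1.
\end{equation}
Put $r=(x_1^2+x_2^2)^{1/2}$. Choose $R_0$ large and $r_1>0$ small, so that $\partial\Sigma\subset\{|x|<R_0\}$, $r_1$ is a regular value of $r$ on $\partial\Sigma$, and ${\rm supp}\,\Omega\subset\{|x|<R_0,\ r>r_1\}$. Then
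$$K=\{x\in\Sigma:\ |x|<R_0,\ r>r_1\}$$
is a bounded invariant Lipschitz set. We write $\|\cdot\|_K$ for the norm in $L_2(K)$.

By \eqref{theta}, the form
$$a(u,w)=\int\langle\nabla u,\nabla w\rangle_*-(bu|bw)+\mu^2(N^2u|w)$$
is equivalent to $\|\nabla u\|^2+\mu^2\|u\|^2$. On $X_m$ we have $\beta u=bu-im\Omega u$, hence
\begin{equation}\label{split}
\begin{aligned}
G(u,w)&=(u|bw)-(bu|w)+2im(\Omega u|w),\\
V(u,w)&=a(u,w)+(im\Omega u|bw)+(bu|im\Omega w)-m^2(\Omega u|\Omega w).
\end{aligned}
\end{equation}
Together with \eqref{hardy} this gives
\begin{equation}\label{garding}
V(u)\geq\tfrac12a(u)-C_0m^2\|u\|_K^2,\qquad m^2\|u\|_K^2\leq Ca(u),\qquad u\in X_m.
\end{equation}

\subsection{The pencil}
For $\ve,s\in[0,1]$ we consider the equation
\begin{equation}\label{damped}
(\phi_{tt}|w)+sG(\phi_t,w)+V(\phi,w)+\ve(\phi_t+\phi|w)=0,\quad w\in X_m.
\end{equation}
The associated operators from $X_m$ to its antidual are defined by
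$$P_{\ve,s}(\lambda)(u,w)=(\lambda^2+\ve\lambda+\ve)(u|w)+s\lambda G(u,w)+V(u,w).$$
We put $P_\ve=P_{\ve,1}$ and $P=P_{0,1}$. All forms are rotation invariant, so an equation which holds for $u\in X_m$ and all $w\in X_m$ holds for all $w\in X$.

The terms in \eqref{split} which contain $\Omega$ define compact operators. If they are omitted, the real part of $\lambda^{-1}P_{\ve,s}(\lambda)(u,u)$ is at least
$$\re\lambda\,\big(\|u\|^2+|\lambda|^{-2}a(u)\big).$$
So $P_{\ve,s}(\lambda)$ is Fredholm of index $0$ for $\re\lambda>0$. By \eqref{garding} it is invertible for large real $\lambda$.

We use the following facts on holomorphic Fredholm families which are invertible at one point; see \cite{GS} and \cite[Appendix A]{KM}. The eigenvalues, that is, the points of non-invertibility, are isolated and have finite algebraic multiplicity. The total multiplicity inside a contour free of eigenvalues is unchanged by small holomorphic perturbations. Finally, the multiplicity of $\lambda$ for $P_{\ve,s}$ equals the dimension of the space of solutions $e^{\lambda t}p(t)$ of \eqref{damped}, where $p$ is a polynomial with coefficients in $X_m$. In particular, $n_m$ is the number of eigenvalues of $P$ in $\re\lambda>0$.

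\subsection{A positive energy}
Let $\cD=\partial_t+im\Omega$ and
$${\sf F}(\phi;t)=\|\cD\phi(t)\|^2+a(\phi(t))+\ve\|\phi(t)\|^2.$$

\begin{proposition}\label{energy}
There is $\gamma_0>0$, independent of $m$ and $\ve$, such that every solution $\phi\in C^2(\R;X_m)$ of \eqref{damped} with $s=1$ satisfies $|\partial_t{\sf F}|\leq2\gamma_0{\sf F}$. In particular, every eigenvalue of $P_\ve$ has real part at most $\gamma_0$.
\end{proposition}

\begin{proof}
Let $\psi=\cD\phi$. By \eqref{split}, the equation reads
$$(\cD\psi|w)+(\psi|bw)-(b\psi|w)+im((b\Omega)\phi|w)+a(\phi,w)+\ve(\phi_t+\phi|w)=0.$$
We take $w=\psi\in X_m$ and real parts, and obtain
$$\tfrac12\partial_t{\sf F}=-\re\big[im((b\Omega)\phi|\psi)+a(\phi,im\Omega\phi)+\ve(\phi_t|\psi)\big].$$
In $a(\phi,im\Omega\phi)$ the terms without a derivative of $\Omega$ are purely imaginary. The others are bounded by $Cm\|\phi\|_K\|\nabla\phi\|$. Since $m\|\phi\|_K\leq Ca(\phi)^{1/2}$ and $\|\phi_t\|\leq\|\psi\|+Cm\|\phi\|_K$, the right-hand side is bounded by $C{\sf F}$.
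\end{proof}

\subsection{Real frequencies}
We need the theorem of Rellich and Kato in the following form; see \cite[Theorem 17.2.8 and Section 30.2]{Ho}. Let
$$Q=-\partial_j{\sf a}^{jk}\partial_k+i({\sf b}^j\partial_j+\partial_j{\sf b}^j)+{\sf c}$$
have real smooth coefficients outside a ball, with ${\sf a}$ symmetric and
$$\partial^\alpha({\sf a}-I,{\sf b},{\sf c})=O(|x|^{-1-|\alpha|})\quad\mbox{for all }\alpha.$$
If $v$ is of class $H^1$ outside the ball and $Qv=k^2v$ there, with $k>0$, then $v=0$ for large $|x|$.

\begin{proposition}\label{rellich}
Let $\omega\in\R$, $0\neq u\in X_m$ and $P(i\omega)u=0$. Then $u$ vanishes on no non-empty open set, and $|\omega|\leq\mu$.
\end{proposition}

\begin{proof}
The right-hand sides of \eqref{split} are rotation invariant forms on $X$. Hence $u$ solves on $\Sigma$ a second order equation with smooth coefficients and principal symbol $|\xi|_*^2-(b\cdot\xi)^2$. This equation is elliptic by \eqref{theta}, and $\Sigma$ is connected. The first claim therefore follows from unique continuation \cite[Section 17.2]{Ho}.

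For large $|x|$ the function $v=\rho^{1/2}u$ solves $Qv=(\omega^2-\mu^2)v$, where
$${\sf a}^{jk}=N^2h^{jk}-\beta^j\beta^k,\qquad{\sf b}=-\omega\beta,\qquad{\sf c}=\mu^2(N^2-1)+\rho^{-1/2}\partial_j({\sf a}^{jk}\partial_k\rho^{1/2}).$$
By (H1) the quoted theorem applies if $|\omega|>\mu$, and it contradicts the first claim.
\end{proof}

\section{The Morse Index of the Energy}

We recall the semiclassical Weyl law. Let $U\subset\R^n$ be a bounded Lipschitz set. Let $p(y,\eta)=A(y)\eta\cdot\eta+2B(y)\cdot\eta+W(y)$ have real coefficients which are smooth on $\bar U$, with $A$ positive definite. Then the Morse index of
\begin{equation}\label{semi}
\int_U\big(\hbar^2A\nabla f\cdot\nabla\bar f+2\hbar\im(\bar fB\cdot\nabla f)+W|f|^2\big)\,dy,
\end{equation}
on $H^1_0(U)$ as well as on $H^1(U)$, is $(2\pi\hbar)^{-n}({\rm vol}\{p<0\}+o(1))$ as $\hbar\to0$. This is the standard result of Dirichlet--Neumann bracketing \cite{BS}. After the coefficients have been frozen on a small cube, the first order term is removed by a factor $e^{i\eta_0\cdot y/\hbar}$.

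Let $X_m^0=X_m\cap H^1_0(K)$, functions being extended by zero. For $|\delta|<1$ we denote by $\kappa_m(\delta)$ and $\kappa_m^0(\delta)$ the Morse indices of $V-\delta a$ on $X_m$ and on $X^0_m$.

\begin{proposition}\label{weyl}
These indices are finite. There is a continuous function $c$ on $(-1,1)$ such that $m^{1-d}\kappa_m(\delta)$ and $m^{1-d}\kappa^0_m(\delta)$ both tend to $c(\delta)$ as $m\to\infty$.
\end{proposition}

\begin{proof}
Outside $K$ the integrand of $V-\delta a$ is that of $(1-\delta)a$, and so is nonnegative. Hence $\kappa_m^0(\delta)\leq\kappa_m(\delta)\leq\kappa_m^1(\delta)$. Here the last number is the index of the same form, integrated over $K$ only, on $\{u\in H^1(K):\Phi u=imu\}$. It is finite by \eqref{split} and the compactness of the embedding $H^1(K)\subset L_2(K)$.

Write $u=e^{im\varphi}f(y)$, where $y=(r,x_3,\dots,x_d)$ runs through the meridian section $U$ of $K$, and let $\hbar=1/m$. Then $m^{-2}(V-\delta a)$ has the form \eqref{semi}. Up to a positive factor depending on $y$, its symbol is
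$$p_\delta(y,\eta)=|\xi|_*^2-(\beta\cdot\xi)^2-\delta\big(|\xi|_*^2-(b\cdot\xi)^2\big),\qquad\xi=d\varphi+\eta\cdot dy,$$
apart from the mass term, which changes $W$ by $O(\hbar^2)$. The fields $\beta$ and $b$ have the same $y$-components, so the part which is quadratic in $\eta$ is positive definite by \eqref{theta}.

The set $\{p_\delta=0\}$ has measure zero. Therefore the mass term does not affect the leading asymptotics, and
$$c(\delta)=(2\pi)^{1-d}\,{\rm vol}\{(y,\eta)\in U\times\R^{d-1}:\ p_\delta(y,\eta)<0\}$$
is continuous. The Weyl law, applied to $\kappa^0_m(\delta)$ and $\kappa^1_m(\delta)$, gives the claim.
\end{proof}

We put $c_g=c(0)$. It is shown in the Appendix that $c_g>0$ if and only if $\cE\neq\emptyset$.

\section{The Unstable Eigenvalues}

{\bf 1.} \, Suppose $P_{\ve,s}(\lambda)u=0$ with $\re\lambda>0$ and $u\neq0$. Testing with $\lambda u$ and taking real parts removes the term $G$, and leaves
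\begin{equation}\label{id}
\re\lambda\,\big[(|\lambda|^2+\ve)\|u\|^2+V(u)\big]+\ve|\lambda|^2\|u\|^2=0.
\end{equation}
So the bracket is nonpositive, and \eqref{garding} yields
\begin{equation}\label{apriori}
(|\lambda|^2+\ve)\|u\|^2+\tfrac12a(u)\leq C_0m^2\|u\|_K^2.
\end{equation}
In particular $\|u\|_K\neq0$, and we always normalize eigenfunctions by $\|u\|_K=1$. Moreover, the bracket is at least $-C_0m^2\|u\|^2$. We conclude that
\begin{equation}\label{region}
|\lambda|^2\leq C_0m^2,\qquad\ve|\lambda|^2\leq C_0m^2\re\lambda.
\end{equation}

\medskip

\noindent
{\bf 2.} \, In this and the next three steps $m$ is fixed. By \eqref{garding} the form $V$ on $X_m$ defines a self-adjoint operator in the closure of $X_m$ in $L_2(\Sigma)$. We denote it by $V$ as well. Its negative spectrum consists of $\kappa_m$ eigenvalues $\nu_k$, with orthonormal eigenfunctions $e_k$. Let $\ve\in(0,1]$ be smaller than all $|\nu_k|$.

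For $s=0$ the pencil is
$$B_\lambda=V+\lambda^2+\ve\lambda+\ve.$$
Since $\im(\lambda^2+\ve\lambda)=(2\re\lambda+\ve)\im\lambda$, its eigenvalues in $\re\lambda>0$ are real. For $\lambda\geq0$ the family $B_\lambda$ is self-adjoint and strictly increasing. It has $\kappa_m$ negative eigenvalues at $\lambda=0$, and it is positive for large $\lambda$. Each of these eigenvalues passes through zero exactly once, with non-zero speed. Hence $P_{\ve,0}$ has exactly $\kappa_m$ eigenvalues in $\re\lambda>0$, counted with algebraic multiplicity.

\medskip

\noindent
{\bf 3.} \, Now let $s$ increase from $0$ to $1$. The operator $P_{\ve,s}(0)=V+\ve$ is invertible and independent of $s$. So there is a disc around $0$ which contains no eigenvalue of any $P_{\ve,s}$. By \eqref{region}, all eigenvalues in $\re\lambda>0$ then lie in one compact subset of this open half-plane. Their total multiplicity is therefore independent of $s$. Thus $P_\ve$ has exactly $\kappa_m$ eigenvalues
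$$\lambda_1^\ve,\dots,\lambda^\ve_{\kappa_m}\quad\mbox{in }\re\lambda>0.$$

\medskip

\noindent
{\bf 4.} \, We remove the friction. By \eqref{region} there is a sequence $\ve\to0$ along which each $\lambda_j^\ve$ has a limit $\lambda_j$. Since $P_\ve\to P$ locally uniformly, the limits with positive real part are precisely the eigenvalues of $P$ in $\re\lambda>0$, with their multiplicities.

Suppose $\lambda_j=i\omega$ with $\omega\in\R\setminus\{0\}$. By \eqref{apriori} the normalized eigenfunctions are bounded in $X_m$. A weak limit $u$ satisfies $P(i\omega)u=0$, and $\|u\|_K=1$ by compactness. Proposition \ref{rellich} gives $|\omega|\leq\mu$. Therefore
\begin{equation}\label{count}
n_m=\kappa_m-\#\{j:\ \lambda_j\in i[-\mu,\mu]\}.
\end{equation}

\medskip

\noindent
{\bf 5.} \, Next we examine the case $\mu=0$, where only $\lambda_j=0$ can cause a loss. Suppose that $\lambda=\lambda_j^\ve\to0$, and let $u=u_\ve$ be normalized eigenfunctions. In this step constants may depend on $m$. By \eqref{apriori}, $\|\nabla u\|$ is bounded. Testing the equation with $e_k$ gives
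$$(\nu_k+\lambda^2+\ve\lambda+\ve)(u|e_k)=-\lambda G(u,e_k).$$
We have $|\beta|\leq C(1+|x|)^{-1}$, so $|G(u,e_k)|\leq C\|\nabla u\|$ by \eqref{hardy}. Hence $|(u|e_k)|\leq C|\lambda|$ for small $\ve$, and \eqref{id} implies
$$(|\lambda|^2+\ve)\|u\|^2\leq-V(u)\leq\sum_k|\nu_k|\,|(u|e_k)|^2\leq C|\lambda|^2.$$
Since $\|u\|\geq1$, it follows that $\|u\|\leq C$ and $\ve\leq C|\lambda|^2$. So a subsequence converges weakly in $X_m$ to a stationary solution $u_0\neq0$.

Let $w\in X_m$ be any stationary solution. Then $V(u,w)=0$, and division of the equation by $\lambda$ yields
$$G(u,w)=-(\lambda+\ve+\ve/\lambda)(u|w)\to0.$$
Hence $G(u_0,w)=0$. Thus no $\lambda_j$ vanishes if $G$ is non-degenerate on the stationary solutions.

If $\beta=-\varpi\Phi$, then $G(w)=2im\int\varpi|w|^2$. Suppose $\varpi\geq0$ and $\varpi\not\equiv0$. By Proposition \ref{rellich}, $G(w)\neq0$ for every stationary solution $w\neq0$ in $X_m$. If $\varpi\equiv0$, then $V$ is positive definite on $X_m$ and there is no such solution.

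\medskip

\noindent
{\bf 6.} \, In general some eigenvalues may be lost in \eqref{count}. The following result limits their number. It is proved in Section 6.

\begin{theorem}\label{low}
Fix $R>0$. Let $\ell_m(\ve)$ be the number of eigenvalues of $P_\ve$ with $\re\lambda>0$ and $|\lambda|\leq R$, counted with algebraic multiplicity. Then
$$\sup_{0\leq\ve\leq1}\ell_m(\ve)=o(m^{d-1})\quad\mbox{as }m\to\infty.$$
\end{theorem}

If $\lambda_j\in i[-\mu,\mu]$, then $|\lambda_j^\ve|\leq\mu+1$ for all small $\ve$ in our sequence. So Theorem \ref{low} with $R=\mu+1$ shows that the last term in \eqref{count} is $o(m^{d-1})$.

\medskip

\noindent
{\bf 7.} \, We collect the results of this section.

\begin{theorem}\label{summary}
For all $m\geq1$ we have $n_m\leq\kappa_m$, and $\kappa_m-n_m=o(m^{d-1})$ as $m\to\infty$. If $\mu=0$ and $G$ is non-degenerate on the stationary solutions in $X_m$, then $n_m=\kappa_m$.
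\end{theorem}

Together with Proposition \ref{weyl} and the end of Step 5, this proves assertions (i), (ii) and (iii) of Theorem \ref{main}.

\section{Rates of Growth}

\subsection{The upper bound}
We prove assertion (iv). Let $P(\lambda)u=0$, where $\|u\|_K=1$ and $\lambda=\gamma-imz$ with $\gamma>0$, $z\in\R$. By \eqref{apriori}, \eqref{region} and Proposition \ref{energy},
$$\|\nabla u\|\leq Cm,\qquad|z|\leq C,\qquad\gamma\leq\gamma_0.$$
In view of the last bound it suffices to consider large $m$.

\medskip

\noindent
{\bf Step 1.} \, Put $f=\Omega-z$ and $Y=\beta+z\Phi=b-f\Phi$. On $X_m$ we have $\lambda-\beta=\gamma-Y$ and $\bar\lambda+\beta=\gamma+Y$. Hence the equation reads
$$\int\langle\nabla u,\nabla w\rangle_*+\mu^2(N^2u|w)+((\gamma-Y)u|(\gamma+Y)w)=0.$$
Let $K_1=\Sigma\cap\{|x|\leq R_0+1\}$, and let $\chi$ be a real smooth invariant function which is constant outside $K_1$. We take $w=\chi u$ and separate real and imaginary parts. By \eqref{hardy}, $|u|\leq C|\nabla u|/m$ on $K_1$. With $j=2\im(u\,\overline{Yu})$ we obtain
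\begin{align}
\Big|\int\chi\big(|\nabla u|_*^2-|Yu|^2+(\mu^2N^2+\gamma^2)|u|^2\big)\Big|&\leq\frac Cm\int|\nabla\chi|\,|\nabla u|^2,\label{real}\\
\gamma\,\Big|\int\chi j\Big|&\leq\frac Cm\int|\nabla\chi|\,|\nabla u|^2.\label{imag}
\end{align}

\medskip

\noindent
{\bf Step 2.} \, By \eqref{theta} there are $\delta>0$ and $\theta_1<1$, independent of $z$, such that $|Y\cdot\xi|\leq\theta_1|\xi|_*$ on $K_1\cap\{|f|\leq2\delta\}$. Choose a smooth invariant function $0\leq\zeta\leq1$ which is supported in this set and equals $1$ on
$$S=K\cap\{|f|\leq\delta\}.$$
As $\nabla f=\nabla\Omega$, we can keep $|\nabla\zeta|\leq C$ uniformly in $z$.

Let $\sigma=e^{\tau m\zeta}-1$ with $\tau>0$, and use \eqref{real} with $\chi=\sigma^2$. Since $|\nabla\chi|\leq C\tau m\,\sigma(\sigma+1)$, we get
$$(1-\theta_1^2)\int\sigma^2|\nabla u|_*^2\leq C\tau\int(2\sigma^2+1)|\nabla u|^2.$$
We fix $\tau$ so small that the term with $\sigma^2$ on the right is absorbed. Then $\int\sigma^2|\nabla u|^2\leq Cm^2$, and so
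\begin{equation}\label{agmon}
\int_S\big(|\nabla u|^2+m^2|u|^2\big)\leq Cm^2e^{-2\tau m}.
\end{equation}

\medskip

\noindent
{\bf Step 3.} \, Let $\chi_0$ be a smooth odd nondecreasing function with $\chi_0=1$ on $[\delta,\infty)$. Put $\chi_1=\chi_0(f)$ and $\chi_2=\chi_0(f)/f\geq0$. Both functions are smooth, constant outside $K$, and have uniformly bounded gradients. Moreover, $\nabla\chi_1$ vanishes outside $S$.

From $bu=Yu+imfu$ we get the pointwise identity
$$mfj=m^2f^2|u|^2+|Yu|^2-|bu|^2.$$
By \eqref{real} with $\chi=\chi_2$, and by \eqref{theta},
$$\int\chi_2|Yu|^2\geq\int\chi_2|\nabla u|_*^2-Cm\geq\int\chi_2|bu|^2-Cm.$$
Multiply the pointwise identity by $\chi_2$ and integrate. For large $m$ this gives
$$m\int\chi_1j\geq m^2\int\chi_1f|u|^2-Cm\geq\delta m^2\int_{K\setminus S}|u|^2-Cm\geq\tfrac12\delta m^2,$$
where we used \eqref{agmon} and $\|u\|_K=1$. On the other hand, \eqref{imag} and \eqref{agmon} yield $\gamma\int\chi_1j\leq Cme^{-2\tau m}$. Hence $\gamma\leq Ce^{-2\tau m}$, which proves (iv).

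\subsection{Growth of general solutions}
We prove assertion (v). By (iii), $P$ has an eigenvalue $\lambda$ with $\gamma=\re\lambda>0$, for some $m$. The operator $P(\lambda)$ has index $0$, and its adjoint is $P(-\bar\lambda)$. So there is a decaying solution $\psi=e^{-\bar\lambda t}w$ of \eqref{weak} with $0\neq w\in X_m$.

Let $\phi\in C^2(\R_+;X)$ be any solution, not necessarily with values in $X_m$. Since $G$ is skew-Hermitian, the quantity
$$L=(\phi_t|\psi_t)+V(\phi,\psi)$$
is independent of $t$. At $t=0$ it is a bounded linear functional of the Cauchy data of $\phi$. It does not vanish on data $(0,\phi_1)$ with $\phi_1\in C_c^\infty(\Sigma)$ and $(\phi_1|w)\neq0$.

Put ${\sf N}(t)=\|\phi_t\|^2+\|\nabla\phi\|^2+\mu^2\|\phi\|^2$. Then $|L|^2\leq Ce^{-2\gamma t}{\sf N}(t)$, with $C$ depending on $\psi$. Since $\beta=b$ outside $K$, conservation of energy and \eqref{theta} give
$${\sf E}(0)={\sf E}(t)\geq C^{-1}{\sf N}(t)-C\|\nabla\phi(t)\|_K^2.$$
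If $L\neq0$, these two inequalities imply (v).

\section{Proof of Theorem \ref{low}}

Take finitely many eigenvalues of $P_\ve$ with $\re\lambda>0$ and $|\lambda|\leq R$, and let $\ell$ be their total multiplicity. It suffices to bound $\ell$. Let $\cM$ be the $\ell$-dimensional space spanned by the corresponding solutions $e^{\lambda t}p(t)$ of \eqref{damped} with $s=1$. In this section constants may depend on $R$.

The difficulty is that these eigenvalues may have long Jordan chains or nearly parallel eigenfunctions. We show that, nevertheless, a subspace of half the dimension consists of almost stationary solutions.

\subsection{Slowly varying solutions}
By Proposition \ref{energy}, ${\sf F}(\phi;0)=0$ implies ${\sf F}(\phi;t)=0$ for all $t$, and hence $\phi=0$. So $|\phi|_\cM^2={\sf F}(\phi;0)$ defines a Hilbert norm on $\cM$. The operator $A=\partial_t$ maps $\cM$ into itself, and its eigenvalues have modulus at most $R$. Proposition \ref{energy} says that the Hermitian part $(A+A^*)/2$ has norm at most $\gamma_0$.

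Choose an orthonormal basis in which $A$ is upper triangular, and let $A_1$ be its strictly upper triangular part. For the Hilbert--Schmidt norms we have
$$\tfrac12\|A_1\|_{HS}^2\leq\|\tfrac12(A+A^*)\|_{HS}^2\leq\gamma_0^2\ell,\qquad\mbox{hence}\qquad\|A\|^2_{HS}\leq(R^2+2\gamma_0^2)\ell.$$
So at least half of the eigenvalues of $A^*A$ do not exceed $2(R^2+2\gamma_0^2)$. Thus there is a subspace $\cM_0\subset\cM$ with $\dim\cM_0\geq\ell/2$ such that
\begin{equation}\label{slow}
{\sf F}(\phi_t;0)\leq C\,{\sf F}(\phi;0),\quad\phi\in\cM_0.
\end{equation}

\subsection{Their initial values}
For $\phi\in\cM$ we have
$$\partial_t\big(\|\phi_t\|^2+V(\phi)+\ve\|\phi\|^2\big)=-2\ve\|\phi_t\|^2\leq0.$$
The expression in parentheses tends to $0$ as $t\to-\infty$, so it is nonpositive at $t=0$. Write $u=\phi(0)$, $u_1=\phi_t(0)$ and $u_2=\phi_{tt}(0)$. By \eqref{garding} we obtain
\begin{equation}\label{nonpos}
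V(u)\leq0,\qquad\|u_1\|^2+\ve\|u\|^2\leq-V(u)\leq Ca(u).
\end{equation}
Hence ${\sf F}(\phi;0)\leq Ca(u)$, and the map $\phi\mapsto u$ is injective. Its image $\cF$ of $\cM_0$ has dimension at least $\ell/2$.

Let $\phi\in\cM_0$. Then \eqref{slow} gives $\|u_2+im\Omega u_1\|^2+a(u_1)\leq Ca(u)$. By \eqref{garding} it follows that
$$\|u_2\|+\|\nabla u_1\|+m\|u_1\|_K+m\|u\|_K\leq Ca(u)^{1/2}.$$
For $w\in X_m^0$ we also have $m\|w\|+\|\nabla w\|\leq Ca(w)^{1/2}$, and $w$ vanishes outside $K$. Equation \eqref{damped} at $t=0$ reads
$$V(u,w)=-(u_2|w)-(u_1|\beta w)+(\beta u_1|w)-\ve(u_1+u|w).$$
Each term on the right gains a factor $1/m$. So with $\eta=C/m$ we have
\begin{equation}\label{almost}
|V(u,w)|\leq\eta\,a(u)^{1/2}a(w)^{1/2},\quad u\in\cF,\ w\in X_m^0.
\end{equation}

\subsection{Comparison of Morse indices}
Fix $\delta\in(0,1)$, and let $m$ be so large that $4\eta\leq\delta$. Choose a subspace $\cN\subset X_m^0$ of dimension $\kappa^0_m(-\delta)$ on which $V\leq-\delta a$. For $u\in\cF$ and $w\in\cN$, \eqref{nonpos} and \eqref{almost} give
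$$V(u+w)\leq2\eta\,a(u)^{1/2}a(w)^{1/2}-\delta a(w)\leq\frac\delta8a(u)-\frac\delta2a(w).$$
Since $a(u)\leq2a(u+w)+2a(w)$, this implies
$$V(u+w)\leq\frac\delta4a(u+w)-\frac\delta4a(w).$$
Taking $u=-w$ we see that $\cF\cap\cN=\{0\}$. The inequality also shows that $V-\delta a$ is negative definite on $\cF\oplus\cN$. Consequently
$$\ell\leq2\dim\cF\leq2\big(\kappa_m(\delta)-\kappa_m^0(-\delta)\big).$$
Neither this bound nor the condition on $m$ involves $\ve$. By Proposition \ref{weyl},
$$\limsup_{m\to\infty}\ m^{1-d}\sup_{0\leq\ve\leq1}\ell_m(\ve)\leq2\big(c(\delta)-c(-\delta)\big).$$
The right-hand side tends to $0$ as $\delta\to0$. This proves Theorem \ref{low}.

\section{Appendix}

\noindent
{\bf (a) The constant $c_g$.} \, Off the axis, (H2) says that the plane spanned by $T$ and $\Phi$ is timelike. So
$$q=g(T,\Phi)^2-g(T,T)g(\Phi,\Phi)>0.$$
The orthogonal complement of this plane is spacelike, and induces a Riemannian metric $\hat g$ in the meridian variables $y$. The covector $\xi=d\varphi+\eta\cdot dy$ satisfies $\xi(T)=0$ and $\xi(\Phi)=1$. Splitting it along the plane and its complement, we find
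$$N^{-2}p_0(y,\eta)=g^{-1}(\xi,\xi)=-\frac{g(T,T)}{q}+|\eta-\eta_0(y)|^2_{\hat g}$$
with some $\eta_0(y)$. Thus $\{\eta:p_0(y,\eta)<0\}$ is an ellipsoid if $g(T,T)>0$, and is empty otherwise. Note that $\cE\subset K$. Let $\hat\cE$ be the meridian section of $\cE$, and let $\omega_{d-1}$ be the volume of the unit ball in $\R^{d-1}$. Then
\begin{equation}\label{cg}
c_g=\frac{\omega_{d-1}}{(2\pi)^{d-1}}\int_{\hat\cE}\Big(\frac{g(T,T)}{g(T,\Phi)^2-g(T,T)g(\Phi,\Phi)}\Big)^{(d-1)/2}d{\rm vol}_{\hat g}.
\end{equation}
This number is positive if and only if $\cE\neq\emptyset$.

\medskip

\noindent
{\bf (b) The hydrodynamic vortex.} \, Let $d=2$, $\Sigma=\{r>r_0\}$, $\mu=0$, and
$$g=-dt^2+dr^2+r^2\big(d\varphi-Br^{-2}dt\big)^2,\qquad B>r_0>0,$$
with the Dirichlet condition. Here $\varpi=Br^{-2}>0$, and on $X_m$
$$V(u)=\int\big(|\nabla u|^2-m^2B^2r^{-4}|u|^2\big)\,dx.$$
The inversion $r\mapsto1/r$ turns this into the form of $-\Delta-m^2B^2$ on the disc of radius $1/r_0$. Let $j_{m,k}$ denote the positive zeros of the Bessel function $J_m$. Then Theorem \ref{main}(ii) and \eqref{cg} give, for every $m\geq1$,
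$$n_m=\#\{k:\ j_{m,k}<mB/r_0\},\qquad c_g=\frac1\pi\Big(\sqrt{B^2/r_0^2-1}-\arccos\frac{r_0}B\Big).$$
The thresholds $j_{m,k}=mB/r_0$ were located by Hod \cite{Hod} from the solutions of frequency zero. The formula shows that exactly one growing mode is gained at each of them.

\end{document}
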